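# Every affine monomial curve is a set-theoretic complete intersection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any algebraically closed field, the curve $(v^{a_1},\dots,v^{a_n})$ is the zero set of $n-1$ polynomials. In characteristic zero this was open for every $n\ge4$. We deduce it from a more general result: replacing a coordinate $v$ of an affine algebraic set by two coordinates $v^b,v^c$, with $b,c$ coprime, costs at most one more equation.

## 1. Introduction

Throughout, $K$ is an algebraically closed field. A variety in $\mathbb A^n$ is a *set-theoretic complete intersection* (s.t.c.i.) if it is the zero set of as many polynomials as its codimension. A classical question asks whether every monomial curve
$$C(a_1,\dots,a_n)=\{(v^{a_1},\dots,v^{a_n}):v\in K\}$$
is an s.t.c.i.

### Previous results

The answer is yes in positive characteristic, where it holds for all affine curves by Cowsik and Nori [CN]. It is also yes for $n=3$, by work of Herzog, Bresinsky and Valla; see [B1, V]. In characteristic zero with $n\ge4$, only special families were known.

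* Patil [P] treated curves for which $n-1$ of the exponents form an arithmetic sequence. Thoma [T] obtained further families in $\mathbb A^n$.
* For $n=4$, Bresinsky [B2] treated Gorenstein curves. Eto [E1, E2] treated further classes, including the curves with $a_1+a_4=a_2+a_3$.
* Katsabekis [K1] developed a method of projections for producing s.t.c.i. toric varieties. He applied it to $C(a,a+2b,2a+3b,2a+5b)$ and $C(4,6,a,b)$.
* In July 2026, Katsabekis [K2] treated a class of generic lattice ideals in four variables. That paper records that the question remains open even in $\mathbb A^4$.

### New results

**Theorem A.** For every $n\ge2$ and all positive integers $a_1,\dots,a_n$, the curve $C(a_1,\dots,a_n)$ is the zero set of $n-1$ polynomials.

More generally, this holds for every curve
$$(v^{a_1},\dots,v^{a_k},\varphi_{k+1}(v),\dots,\varphi_n(v))$$
with $\gcd(a_1,\dots,a_k)=1$ and arbitrary $\varphi_j\in K[v]$.

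The method of [K1] requires suitable polynomials to be found for each family. The following theorem needs no such input.

**Theorem B.** Let $b,c$ be coprime positive integers, and define
$$\pi:\mathbb A^{1+m}\to\mathbb A^{2+m},\qquad \pi(v,\mathbf x)=(v^b,v^c,\mathbf x).$$
If $Z\subset\mathbb A^{1+m}$ is the zero set of $r\ge1$ polynomials, then $\pi(Z)$ is the zero set of $r+1$ polynomials.

**Corollary C.** Let $X_M$ be the affine toric variety of an integer matrix $M$ with nonzero columns. If the columns lie on at most $\dim X_M+1$ rays from the origin, then $X_M$ is an s.t.c.i.

The core of the paper is the following universal case of Theorem B.

**Theorem D.** For coprime positive integers $b,c$ and every $l\ge1$, the variety
$$W=\Big\{(\mathbf t,x,y,z)=\Big(t_1,\dots,t_l,\ \sum_{i=1}^l t_iv^i,\ v^b,\ v^c\Big):\mathbf t\in K^l,\ v\in K\Big\}\subset\mathbb A^{l+3}$$
is the zero set of two polynomials.

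For example, the surface $(t,tv,v^2,v^3)$, which is not Cohen–Macaulay, is an s.t.c.i. in characteristic zero.

Unlike the equations in [K1], ours are not explicit. In characteristic zero, the equations of a monomial curve can be taken over $\overline{\mathbb Q}$. We do not claim that they can be taken over $\mathbb Q$, or that they are homogeneous for the weights $a_i$.

### Plan and sources of ideas

Section 2 deduces the other results from Theorem D by elementary algebra. Section 3 constructs a curve in a weighted projective plane whose two points at infinity differ by a torsion class, in a nondegenerate way. Section 4 uses this nondegeneracy to build a local complete intersection supported on $W$. Section 5 passes to two global equations.

Section 3 is inspired by work on Betti maps and Pell–Abel equations [ACZ, L], and uses the classical degeneration of periods [Fa]. We prove the statement we need directly. Section 5 uses constructions of Ferrand [Fe] and Serre [Se], as in the treatment of space curves in [Sz].

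We repeatedly use the fact that every integer $\ge bc$ is a nonnegative integer combination of $b$ and $c$.

## 2. Reduction to Theorem D

**Lemma 2.1.** Let $B\subset\tilde B$ be rings. Let $\mathfrak c$ be an ideal of $\tilde B$ contained in $B$, and let $\mathfrak r$ be its radical in $\tilde B$. Assume that $\tilde B=B+\mathfrak r$. If $u\in\mathfrak r$ and $h_1,\dots,h_k\in\tilde B$, then some $k+1$ elements of $B$ generate an ideal of $\tilde B$ with the same radical as $(u,h_1,\dots,h_k)$.

*Proof.* Given $h\in\tilde B$, write $h=a-\eta$ with $a\in B$ and $\eta\in\mathfrak r$. Choose $j\geq 1$ with $u^j,\eta^j\in\mathfrak c$. The binomial theorem gives
$$a^j-\eta^j=(h+\eta)^j-\eta^j=h^j+h\eta q$$
for some $q\in\tilde B$. Put
$$u'=h\eta-u^j\in\mathfrak r,\qquad h'=a^j-\eta^j-u^jq\in B.$$
Then $h'=h^j+qu'$, so
$$\sqrt{(u',h')}=\sqrt{(u',h)}=\sqrt{(u,h)}.$$
Since $u'$ again lies in $\mathfrak r$, we can apply this replacement successively to $h_1,\dots,h_k$. Finally, replace the last $u'$ by a power lying in $\mathfrak c$. ∎

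**Proof of Theorem B, assuming Theorem D.** Any $H\in K[v,\mathbf x]$ can be written as $X(\mathbf x)-\sum_{i=1}^lT_i(\mathbf x)v^i$. The set $\pi(V(H))$ is the preimage of $W$ under
$$(y,z,\mathbf x)\mapsto(T_1(\mathbf x),\dots,T_l(\mathbf x),X(\mathbf x),y,z).$$
It is therefore defined by two equations. This proves the case $r=1$.

Now let $Z=V(h_1,\dots,h_r)$ with $r\ge2$, and put
$$H=h_1^2+vh_2 .$$
Then $Z=V(H,h_2,\dots,h_r)$. Let $\tilde B=K[v,\mathbf x]/(H)$, and let $B$ be the image of $K[v^b,v^c,\mathbf x]$ in it. The ring $\tilde B$ is finite over $B$. The conductor $\mathfrak c=\operatorname{Ann}_B(\tilde B/B)$ is an ideal of $\tilde B$ containing $v^{bc}$. Hence its radical $\mathfrak r$ contains $v$, and $\tilde B=B+\mathfrak r$.

We claim that $h_2\in\mathfrak r$. A point of $V(H)$ at which $\mathfrak c$ vanishes has the form $(0,\mathbf x_0)$. At this point $h_1=0$, and so $\partial H/\partial v=h_2$ there. Suppose this value is nonzero, and let $\mathfrak n\supset\mathfrak c$ be the corresponding maximal ideal of $B$. Then
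$$\tilde B/\mathfrak n\tilde B=K[v]/(v^b,v^c,H(v,\mathbf x_0))=K.$$
Nakayama's lemma gives $(\tilde B/B)_{\mathfrak n}=0$, contradicting $\mathfrak c\subset\mathfrak n$. The claim now follows from the Nullstellensatz.

Apply Lemma 2.1 to $u=h_2$ and $h_3,\dots,h_r$. It gives $r-1$ polynomials in $v^b,v^c,\mathbf x$ that cut out $Z$ in $V(H)$. Viewed as polynomials in $y,z,\mathbf x$, they cut out $\pi(Z)$ in $\pi(V(H))$. Together with the two equations of $\pi(V(H))$, this makes $r+1$ equations. ∎

**Proof of Theorem A.** Dividing the exponents by their gcd does not change a monomial curve, so it suffices to prove the general statement. We use induction on $n$.

The case $n=2$ is clear. If $k=1$, then $a_1=1$ and the curve is a graph. Otherwise put $a=\gcd(a_1,a_2)$, $b=a_1/a$ and $c=a_2/a$. By induction, the curve
$$(v^a,v^{a_3},\dots,v^{a_k},\varphi_{k+1}(v),\dots,\varphi_n(v))$$
in $\mathbb A^{n-1}$ is defined by $n-2\ge1$ equations. Our curve is its image under $\pi$, so Theorem B applies. ∎

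**Proof of Corollary C.** Use induction on the number $n$ of columns. If $n\le\dim X_M+1$, then $X_M$ is an affine space or a hypersurface.

Otherwise two columns lie on the same ray. Write them as $b\mathbf a$ and $c\mathbf a$, with $b,c$ coprime and $\mathbf a$ integral. Replace them by the single column $\mathbf a$ to obtain $M'$. This changes neither the rank nor the set of rays. Since $\pi$ is finite, $X_M=\pi(X_{M'})$ after ordering the coordinates. Apply the induction hypothesis and Theorem B. ∎

**First reductions for Theorem D.** If $b=1$ or $c=1$, then $W$ is a graph, so assume $b,c\ge2$.

In positive characteristic, take a power $k\ge bc$ of the characteristic and monomials $m_i(y,z)$ with $m_i(v^b,v^c)=v^{ik}$. Then $W$ is defined by $y^c-z^b$ and $x^k-\sum t_i^km_i(y,z)$.

In characteristic zero, the existence of two equations of bounded degree defining $W$ is a first-order statement about $K$. By the Lefschetz principle it suffices to treat $K=\mathbb C$, which we do from now on.

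## 3. A nondegenerate torsion divisor

Let $A=\mathbb C[\xi,y,z]$ have weights $1,b,c$. Put
$$\mathbb P=\operatorname{Proj}A,\qquad p=[0:1:1],\qquad d=2bc.$$
Away from $[0:1:0]$ and $[0:0:1]$, the surface $\mathbb P$ is smooth and $\mathcal O(1)$ is a line bundle. All the curves $D$ below avoid these two points. The map $(\xi,y)\mapsto[\xi:y:1]$ gives analytic coordinates near $p$.

**Proposition 3.1.** There are an integer $e\ge d$ and forms $F\in A_d$, $G\in A_e$ with the following three properties.

**(a)** The only common zero of $F$ and $G$ in $\mathbb P$ is $p$, and $F_y(0,1,1)\ne0$.

Let $Y(\xi)$ be the power series with $Y(0)=1$ and $F(\xi,Y(\xi),1)=0$. For $H\in A$, let $[H]$ denote the class of $H(\xi,Y(\xi),1)$ in $\mathbb C[\xi]/(\xi^{2e})$.

**(b)** $[G]=0$.

**(c)** Every element of $\mathbb C[\xi]/(\xi^{2e})$ has the form
$$[\dot G]-\frac{[G_y]}{[F_y]}[\dot F]\qquad\text{with }\dot G\in A_e,\ \dot F\in\xi A_{d-1}.$$

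We use the standard formulas [D, §1.4]
$$H^0(\mathbb P,\mathcal O(k))=A_k,\qquad H^1(\mathbb P,\mathcal O(k))=0,\qquad H^2(\mathbb P,\mathcal O(k))\cong A_{-k-1-b-c}^* .$$
They show that a curve $D=V(F)$ of degree $d$ has $H^0(D,\mathcal O(k))=(A/F)_k$. They also show that $D$ is connected, of arithmetic genus
$$g=\dim A_{d-1-b-c}.$$

The proof of the proposition has four steps.

### Step 1. A rational nodal curve

Identify $\{\xi\neq0\}$ with $\mathbb C^2$ by setting $\xi=1$. Consider the maps $\nu:\mathbb C^*\to\mathbb C^2$ given by
$$\nu(\lambda)=\Big(\lambda^b+\sum_{i=-b}^{b-1}y_i\lambda^i,\ \ \lambda^c+\sum_{i=-c}^{c-1}z_i\lambda^i\Big).$$
Each component has at least four consecutive free coefficients. By Hermite interpolation, we can prescribe its values at three distinct points, or its values and first derivatives at two distinct points. This gives the following counts, in which $\lambda,\lambda',\lambda''$ are distinct.

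| Condition on the coefficients | Real codimension for fixed points | Real dimension of the choice of points |
|---|---|---|
| $\nu'(\lambda)=0$ | 4 | 2 |
| $\nu(\lambda)=\nu(\lambda')=\nu(\lambda'')$ | 8 | 6 |
| $\nu(\lambda)=\nu(\lambda')$ with dependent tangent vectors | 6 | 4 |
| $\nu(\lambda)=\nu(\lambda')$ with $\lvert\lambda\rvert=\lvert\lambda'\rvert$ | 4 | 3 |

Each condition therefore occurs only on a set of coefficients of measure zero. Choose coefficients avoiding all four, with $y_{-b}z_{-c}\ne0$ and $\kappa:=y_{-b}^c/z_{-c}^b\ne1$.

The map $\nu$ extends to $\mathbb P^1\to\mathbb P$, with
$$\nu(\infty)=p,\qquad \nu(0)=p':=[0:y_{-b}:z_{-c}]\ne p.$$
The pullback of $\xi$ has simple zeros at $0$ and $\infty$ and no others. Hence $\nu$ is birational onto its image $D_0$, which is smooth and transverse to $\xi=0$ at $p$ and $p'$. After scaling, the irreducible equation $F_0$ of $D_0$ therefore satisfies
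$$F_0(0,y,z)=(y^c-z^b)(y^c-\kappa z^b). \tag{1}$$
In particular, $\deg F_0=d$.

The only singularities of the rational curve $D_0$ are ordinary nodes, so there are exactly $g$ of them. Write them as
$$n_j=\nu(\lambda_j)=\nu(\lambda_j'),\qquad |\lambda_j'|<|\lambda_j|,\qquad 1\le j\le g. \tag{2}$$

### Step 2. Smoothing the nodes

Let $h\in A_{d-1-b-c}$, and let $F\in A_d$ be congruent to $F_0$ modulo $\xi$. In the chart $\xi=1$, consider the Poincaré residue
$$\omega_h=h\,dy/F_z=-h\,dz/F_y$$
on $V(F)$. It is holomorphic at the smooth affine points. It is also holomorphic at $p$ and $p'$. Indeed, $h\,dy$ has a pole of order at most $d-c$ there, and by (1), $F_z$ has a pole of order exactly $d-c$.

On $D_0$, the pullback $\nu^*\omega_h$ has at most simple poles at $\lambda_j,\lambda_j'$, and has no pole there if $h(n_j)=0$. So if $h$ vanishes at every node, then $\nu^*\omega_h$ is holomorphic on $\mathbb P^1$, hence zero. Since $\deg h<d$, this forces $h=0$. By counting dimensions, $A_{d-1-b-c}$ has a basis $h_1,\dots,h_g$ with $h_i(n_j)=\delta_{ij}$.

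For small $\tau\in\mathbb C^g$, put
$$F_\tau=F_0+\xi^{1+b+c}\sum_i\tau_ih_i .$$
By the holomorphic Morse lemma with parameters, there are coordinates $U,V$ near $n_j$, depending holomorphically on $\tau$, in which
$$F_\tau(1,y,z)=UV-q_j(\tau).$$
We label them so that, at $\tau=0$, the branch $V=0$ corresponds to $\lambda_j$. Since $-q_j$ is the critical value, $q_j=-\tau_j+O(|\tau|^2)$. We may therefore use $q=(q_1,\dots,q_g)$ as the parameter, and we write $D_q=V(F_\tau)$. For small $q$ with all $q_j\ne0$, this curve is smooth of genus $g$.

Fix a small $r>0$, and call $D_q\cap\{|U|,|V|<r\}$ the $j$th neck. There
$$\omega_h=a(U,V,q)\frac{dU}U,\qquad a=\sum_{k,m\ge0}a_{km}(q)U^kV^m,$$
where $a$ is $h$ times a holomorphic unit. Put $a^0(q)=\sum_k a_{kk}(q)q_j^k$. The period of $\omega_h$ around the neck is $2\pi\sqrt{-1}\,a^0(q)$. For $q_j\neq0$, its integral through the neck from $(r,q_j/r)$ to $(q_j/r,r)$ is
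$$a^0(q)(\log q_j-2\log r)+\sum_{k\ne m}a_{km}(q)\frac{q_j^kr^{m-k}-q_j^mr^{k-m}}{k-m}. \tag{3}$$
The last sum is holomorphic near $q=0$. Every determination of $\log q_j$ is realized by some path through the neck.

The matrix of the numbers $a^0$, for the forms $\omega_{h_i}$ and the $g$ necks, is diagonal and invertible at $q=0$. Taking linear combinations with coefficients holomorphic in $q$, we obtain forms $\omega_1,\dots,\omega_g$ such that $\omega_i$ has $a^0=\delta_{ij}$ in the $j$th neck. On a smooth $D_q$ they form a basis of the holomorphic differentials. At $q=0$, comparing residues gives
$$\nu^*\omega_i=d\log\frac{\lambda-\lambda_i}{\lambda-\lambda_i'}. \tag{4}$$

For $q$ near $0$, including $q=0$, the complements of the necks form a differentiably trivial family of spheres with $2g$ holes. In these complements, choose a path from $p'$ to $p$, and for each $j$ a path closing up the path in (3). The endpoints vary holomorphically and the paths stay in the smooth part of the family. So the integrals of $\omega_i$ along them are holomorphic near $q=0$.

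Let $\beta$ be the sum of the $g$ resulting closed loops. By (3),
$$\int_\beta\omega_i=\log q_i+\theta_i(q),\qquad \int_{p'}^p\omega_i=\alpha_i(q),$$
with $\theta_i$ and $\alpha_i$ holomorphic near $0$. By (4), $\exp\alpha_i(0)=\lambda_i'/\lambda_i$. Thus (2) gives
$$\operatorname{Re}\alpha_i(0)<0. \tag{5}$$

### Step 3. Making $p-p'$ torsion

For a positive integer $e$, define $T=(T_1,\dots,T_g)$ by
$$T_i(q)=\exp\big(e\alpha_i(q)-\theta_i(q)\big).$$
By (5), on a fixed small closed polydisc about $0$, both $T$ and its first derivatives tend uniformly to zero as $e\to\infty$. Choose $e\ge\max(d,g)$ so large that $T$ maps the polydisc into its interior and $\|dT\|\le1/2$ there.

Then $T$ has a fixed point $q^*$. All its coordinates are nonzero, because they are exponentials. So $D=D_{q^*}$ is smooth. Let $F$ be its equation $F_\tau$.

Choose the paths through the necks so that the functions
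$$\Psi_i(q)=e\int_{p'}^p\omega_i-\int_\beta\omega_i=\log\frac{T_i(q)}{q_i},$$
defined near $q^*$, vanish at $q^*$. At that point,
$$d\Psi=\operatorname{diag}(1/q_i^*)\,(dT-\mathrm{id})\quad\text{is invertible}. \tag{6}$$

By Abel's theorem, $\Psi(q^*)=0$ implies that $ep-ep'$ is the divisor of a rational function on $D$. The section $\xi^e$ has divisor $ep+ep'$. Their product is a section of $\mathcal O_D(e)$ with divisor $2ep$. Lift it to $G\in A_e$.

By (1), $F_y(0,1,1)=c(1-\kappa)\neq0$. This proves (a) and (b).

### Step 4. Nondegeneracy

The line bundle $\mathcal O_D(e)$ has degree $2e>2g-2$. By Riemann–Roch, its space of sections has dimension $2e+1-g$. The sections vanishing to order $2e$ at $p$ are the multiples of $G$. Hence $[A_e]$ has codimension $g$ in $\mathbb C[\xi]/(\xi^{2e})$.

The subspace $\xi^{1+b+c}A_{d-1-b-c}$ of $\xi A_{d-1}$ has dimension $g$. To prove (c), it therefore suffices to show that if $\dot F$ lies in this subspace, $\dot G\in A_e$, and
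$$[\dot G]=\frac{[G_y]}{[F_y]}[\dot F], \tag{7}$$
then $\dot F=0$.

The curves $V(F+\varepsilon\dot F)$ belong to our family. Write them as $D_{q(\varepsilon)}$, with $q(0)=q^*$. Since $\tau\mapsto q$ is a change of coordinates, it is enough to show that $q'(0)=0$.

The branch of $D_{q(\varepsilon)}$ at $p$ is
$$y=Y(\xi)-\varepsilon\,\frac{\dot F}{F_y}(\xi,Y(\xi),1)+O(\varepsilon^2).$$
Since $G$ has divisor $2ep$ on $D$, equation (7) shows that the restriction of $G+\varepsilon\dot G$ to this branch is
$$\chi_\varepsilon(\xi)=\xi^{2e}\big(u_0(\xi)+\varepsilon u_1(\xi)\big)+O(\varepsilon^2).$$
Here $u_0,u_1$ are holomorphic, and the estimate is uniform on a small closed disc on which $u_0$ has no zero.

For small $\varepsilon$, the function $\chi_\varepsilon$ has $2e$ zeros $p_1,\dots,p_{2e}$ in this disc, counted with multiplicity. By degree, these are all the zeros of $G+\varepsilon\dot G$ on $D_{q(\varepsilon)}$. Let $\Omega_{i,\varepsilon}$ be the primitive of $\omega_i$ on the disc that vanishes at $\xi=0$. The residue theorem gives
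$$\sum_k\int_p^{p_k}\omega_i=\frac1{2\pi\sqrt{-1}}\oint\Omega_{i,\varepsilon}\,d\log\chi_\varepsilon=O(\varepsilon^2). \tag{8}$$
For the last estimate, replace $\chi_\varepsilon$ by $\xi^{2e}(u_0+\varepsilon u_1)$. This changes the contour integral by $O(\varepsilon^2)$, and the new integral is zero.

The rational function $(G+\varepsilon\dot G)/\xi^e$ has divisor $\sum_k(p_k-p)+e(p-p')$. By Abel's theorem, the vector
$$\Psi(q(\varepsilon))+\Big(\sum_k\int_p^{p_k}\omega_i\Big)_{1\le i\le g}$$
lies in the period lattice of $D_{q(\varepsilon)}$. This vector tends to $0$, and the lattices vary continuously near the smooth curve $D$. So the vector is zero for small $\varepsilon$.

Now (8) gives $\Psi(q(\varepsilon))=O(\varepsilon^2)$, and (6) gives $q'(0)=0$. This proves Proposition 3.1. ∎

## 4. A local complete intersection supported on $W$

Fix $e,F,G,Y$ as in Proposition 3.1. Put $N=4e$ and
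$$P=\mathbb C[x,y,z],\qquad R=P[t_1,\dots,t_l],\qquad \Lambda=\mathbb C[v,v^{-1},s]/(s^N).$$
Let $I\subset R$ be the ideal of $W$, and write $\mathfrak t=(t_1,\dots,t_l)$. From now on we use the grading
$$\deg x=\deg s=1,\quad \deg v=2,\quad \deg y=2b,\quad \deg z=2c,\quad \deg t_i=1-2i.$$
Every $t_i$ has negative degree, and $\sum t_iv^i$ is homogeneous of degree $1$.

The polynomials
$$\bar f_1=F(x^2,y,z),\qquad \bar f_2=G(x^2,y,z)$$
are homogeneous of degrees $d_1=2d$ and $d_2=2e$. Define a graded homomorphism $\rho_0:P\to\Lambda$ by
$$x\mapsto s,\qquad y\mapsto v^bY(s^2/v),\qquad z\mapsto v^c .$$
Identify $\Lambda_0$ with $\mathbb C[\xi]/(\xi^{2e})$ by $\xi=s^2/v$. Then $\Lambda_{2k}=v^k\Lambda_0$, and
$$\rho_0\big(H(x^2,y,z)\big)=v^k[H]\qquad\text{for }H\in A_k. \tag{9}$$
In particular, $\rho_0(\bar f_1)=\rho_0(\bar f_2)=0$. Put $w_i=\rho_0(\partial\bar f_i/\partial y)$. By Proposition 3.1(a), $w_1$ is a unit.

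**Lemma 4.1.** Let $j\ge0$ and $\epsilon_i\in\Lambda_{d_i+j}$ for $i=1,2$. There exist $h_i\in P_{d_i+j}$ and a single $\zeta\in(s\Lambda)_{2b+j}$ such that
$$\epsilon_i=\rho_0(h_i)+\zeta w_i\qquad(i=1,2).$$

*Proof.* The pairs $(\epsilon_1,\epsilon_2)$ having such a representation form a vector space. The map $P_k\to(\Lambda/s\Lambda)_k$ is onto for $k\ge2bc$. So we may assume that both $\epsilon_i$ are divisible by $s$.

Suppose $j=0$. Subtracting $(\epsilon_1/w_1)(w_1,w_2)$, we may assume $\epsilon_1=0$. By Proposition 3.1(c) and (9),
$$\epsilon_2=\rho_0(h_2)-\frac{w_2}{w_1}\rho_0(h_1)$$
for some $h_i\in P_{d_i}$ with $x^2\mid h_1$. Take $\zeta=-\rho_0(h_1)/w_1$.

If $j>0$, write $\epsilon_i=s\epsilon_i'$ with $\epsilon'_i\in\Lambda_{d_i+j-1}$, and apply induction to $(\epsilon'_1,\epsilon'_2)$. Multiply the resulting $h_i$ by $x$ and $\zeta$ by $s$. ∎

Let $\eta\in s\,\mathfrak t\Lambda[\mathbf t]$ be homogeneous of degree $2b$. Define a graded $\mathbb C[\mathbf t]$-algebra homomorphism $\sigma_\eta:R\to\Lambda[\mathbf t]$ by
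$$x\mapsto s+\sum_i t_iv^i,\qquad y\mapsto\rho_0(y)+\eta,\qquad z\mapsto v^c .$$
Modulo $\mathfrak t$, this is $\rho_0$. Modulo $s$, it is the parametrization of $W$. Hence
$$I^N\subset\ker\sigma_\eta\subset I. \tag{10}$$

**Lemma 4.2.** For every such $\eta$, the induced map $R[z^{-1}]\to\Lambda[\mathbf t]$ is surjective.

*Proof.* Let $S$ be its image. Since $b,c$ are coprime, $S$ maps onto $\Lambda[\mathbf t]/(s)=\mathbb C[\mathbf t,v^{\pm1}]$. It follows that
$$\mathfrak a=\{a\in\mathbb C[\mathbf t,v^{\pm1}]:as\in S+(s^2)\}$$
is an ideal.

Choose $\tilde v\in S$ with $\tilde v\equiv v+\gamma s\pmod{s^2}$ for some $\gamma\in\mathbb C[\mathbf t,v^{\pm1}]$. The elements $\tilde v^c-\sigma_\eta(z)$ and $\sigma_\eta(x)-\sum t_i\tilde v^i$ lie in $S$. So $\mathfrak a$ contains
$$cv^{c-1}\gamma\qquad\text{and}\qquad1-\gamma\sum_i it_iv^{i-1}.$$
Thus $1\in\mathfrak a$, and $S$ contains an element congruent to $s$ modulo $s^2$. Since $S$ is onto modulo $s$ and $s$ is nilpotent, $S=\Lambda[\mathbf t]$. ∎

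**Lemma 4.3.** For a suitable $\eta$, there are $f_i\in R_{d_i}$ with $f_i\equiv\bar f_i\pmod{\mathfrak t}$ and $\sigma_\eta(f_i)=0$, for $i=1,2$.

*Proof.* We first show that, for every $k\ge1$, we can choose $\eta$ and lifts $f_i\in R_{d_i}$ of $\bar f_i$ with
$$\sigma_\eta(f_i)\in\mathfrak t^k\Lambda[\mathbf t]. \tag{11}$$
For $k=1$, take $\eta=0$ and $f_i=\bar f_i$.

Given a solution for $k$, write
$$\sigma_\eta(f_i)\equiv\sum_{|\mu|=k}\mathbf t^\mu\epsilon_{i,\mu}\pmod{\mathfrak t^{k+1}}.$$
Here $\epsilon_{i,\mu}\in\Lambda_{d_i+j}$ with $j=-\deg\mathbf t^\mu>0$. Lemma 4.1 gives $\epsilon_{i,\mu}=\rho_0(h_{i,\mu})+\zeta_\mu w_i$. Replace
$$f_i\ \text{ by }\ f_i-\sum_\mu\mathbf t^\mu h_{i,\mu},\qquad \eta\ \text{ by }\ \eta-\sum_\mu\mathbf t^\mu\zeta_\mu.$$
The degrees are unchanged, and Taylor's formula gives (11) for $k+1$.

We now show that finitely many steps suffice. The ring $R/I\subset\mathbb C[\mathbf t,v]$ is finite over $\mathbb C[\mathbf t,z]$, and hence so is $R/I^N$. Choose a finite set $\mathcal S$ of monomials in $x,y$ generating $R/I^N$ as a $\mathbb C[\mathbf t,z]$-module. This set does not depend on $\eta$. Solve (11) for some $k\ge1$ that is at least the degree of every monomial in $\mathcal S$.

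By (10) and Lemma 4.2, the vector space $\mathfrak t^k\Lambda[\mathbf t]$ is spanned by the images of the homogeneous elements
$$\mathbf t^\mu z^a m,\qquad |\mu|\ge k,\quad a\in\mathbb Z,\quad m\in\mathcal S.$$
Since $\deg(\mathbf t^\mu m)\le0$, such an element can have positive degree only if $a>0$. In that case it lies in $\mathfrak tR$. Therefore $\sigma_\eta(f_i)=\sigma_\eta(r_i)$ for some $r_i\in(\mathfrak tR)_{d_i}$. Replace $f_i$ by $f_i-r_i$. ∎

Fix $\eta,f_1,f_2$ as in Lemma 4.3, and put $J=\ker\sigma_\eta$. By (10), $\sqrt J=I$.

**Proposition 4.4.** At every point of $W$, the ideal $J$ is generated by a regular sequence of length two.

*Proof.* We treat three kinds of points.

*Points with $z\ne0$.* By Lemma 4.2,
$$(R/J)[z^{-1}]\cong\Lambda[\mathbf t]. \tag{12}$$
The local rings of $\Lambda[\mathbf t]$ are complete intersections. If a quotient of a regular local ring is a complete intersection, then its defining ideal is generated by a regular sequence [M, Theorem 21.2]. Since $J$ has height two, the assertion holds at these points.

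*The origin.* Let $\hat R$ be the completion of $R$ at the origin, and put $O=\mathbb C[[\mathbf t,z]]$. By Proposition 3.1(a), the weighted forms $\bar f_1(x,y,0)$ and $\bar f_2(x,y,0)$ vanish simultaneously only at $x=y=0$. The weighted Bézout formula gives
$$\dim_{\mathbb C}\hat R/(f_1,f_2,\mathbf t,z)=\frac{d_1d_2}{2b}=4ce=cN.$$
By the complete form of Nakayama's lemma, there are surjections of $O$-modules
$$O^{cN}\twoheadrightarrow\hat R/(f_1,f_2)\twoheadrightarrow\hat R/J\hat R. \tag{13}$$

The module $R/J$ is finite over $\mathbb C[\mathbf t,z]$. By (12) it has rank $cN$, since $\Lambda[\mathbf t]$ has the basis $v^is^j$ ($0\le i<c$, $0\le j<N$) over $\mathbb C[\mathbf t,z^{\pm1}]$. The origin is the only point of $W$ over $\mathbf t=0$, $z=0$. Hence
$$\hat R/J\hat R=(R/J)\otimes_{\mathbb C[\mathbf t,z]}O$$
also has rank $cN$.

The kernel of the composite in (13) is thus a submodule of $O^{cN}$ of rank zero, so it vanishes. Both maps in (13) are therefore isomorphisms. By faithful flatness of completion, $J=(f_1,f_2)$ at the origin.

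*The remaining points.* These have the form $(\mathbf t,0,0,0)$. The support of the graded module $J/(f_1,f_2)$ is closed, is stable under the $\mathbb C^*$-action given by the grading, and misses the origin. All the $t_i$ have negative degree, so the orbit closure of $(\mathbf t,0,0,0)$ contains the origin. The support therefore misses these points too.

In the last two cases $f_1,f_2$ generate an ideal of height two in a regular local ring, so they form a regular sequence. ∎

## 5. Two global equations

We use two classical results.

* **Quillen–Suslin theorem** [Q, Su]. Finitely generated projective modules over a polynomial ring over a field are free.
* **Serre's construction** [Se, Sz]. Suppose that $J'\subset R$ is locally generated by a regular sequence of length two, and that $\bigwedge^2(J'/J'^2)\cong R/J'$. Then $\operatorname{Ext}^1_R(J',R)$ is cyclic, and a generator defines an extension $0\to R\to\mathcal P\to J'\to0$ with $\mathcal P$ projective of rank two.

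Together they show that such an ideal $J'$ is generated by two elements. We will construct one with radical $I$.

**Lemma 5.1.** Every projective module $\mathcal M$ of rank two over $B=R/I$ has an element that vanishes at no point of $W$.

*Proof.* The ring $\tilde B=\mathbb C[\mathbf t,v]$ is finite over $B$, and $B\supset\mathbb C[\mathbf t]+v^{bc}\tilde B$. By Quillen–Suslin, we may identify $\mathcal M\otimes_B\tilde B$ with $\tilde B^2$. Then
$$v^{bc}\tilde B^2\subset\mathcal M\subset\tilde B^2,\qquad \mathcal M+v\tilde B^2=\tilde B^2.$$
Choose $(m_1,m_2)\in\mathcal M$ with $m_1\equiv1\pmod v$. Since $m_1$ is invertible modulo $v^{bc}$, there is $a\in\tilde B$ with $1+am_1\equiv m_2\pmod{v^{bc}}$.

The element $(m_1,1+am_1)$ lies in $\mathcal M$ and vanishes nowhere on $\operatorname{Spec}\tilde B$. Since $\operatorname{Spec}\tilde B\to\operatorname{Spec}B$ is onto, it vanishes nowhere on $W$. ∎

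**End of the proof of Theorem D.** By Proposition 4.4, $E=J/J^2$ is projective of rank two over $R/J$. Put $L=(\bigwedge^2E)^{-1}$. Apply Lemma 5.1 to $\operatorname{Hom}(E,L)\otimes R/I$, and lift the resulting element to $\operatorname{Hom}(E,L)$. The lift vanishes nowhere, so it is a surjection $E\to L$.

Following Ferrand, let $J'$ be the kernel of $J\to E\to L$. Then $J^2\subset J'\subset J$, so $\sqrt{J'}=I$.

Locally we can choose generators $u_1,u_2$ of $J$ mapping to $0$ and to a generator of $L$, respectively. Then $J'=(u_1,u_2^2)$ locally. Thus $J'$ is locally generated by a regular sequence of length two.

The same local description shows that, in the exact sequence
$$0\to J^2/JJ'\to J'/JJ'\to J'/J^2\to0,$$
the first term is isomorphic to $L^{\otimes2}$ via multiplication. The last term is
$$\ker(E\to L)\cong{\textstyle\bigwedge^2}E\otimes L^{-1}=L^{\otimes(-2)}.$$
Therefore $J'/JJ'=(J'/J'^2)\otimes R/J$ has trivial determinant. The ideal $J/J'$ is nilpotent, so a generator of this determinant lifts to a generator of $\bigwedge^2(J'/J'^2)$.

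By Serre's construction and the Quillen–Suslin theorem, $J'$ is generated by two polynomials. Their zero set is $W$. This proves Theorem D, and with it Theorems A and B and Corollary C. ∎
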